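# A multi-term double return times theorem for commuting transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_1,T_2$ be arbitrary commuting invertible measure-preserving transformations of a probability space, and let $f_1,f_2$ be bounded. We prove that for almost every $x$ the sequence $f_1(T_1^nx)f_2(T_2^nx)$ is a universally good weight for the pointwise ergodic theorem. It is also a good weight for the multi-term return times theorem of every length, simultaneously for all nilsequence twists. As a first step we prove that double ergodic averages for two commuting transformations converge almost everywhere.

## 1. Introduction

Write $\mathbb E_{n\le N}=\frac1N\sum_{n=1}^N$. A *system* $(Y,\rho,S)$ is a probability space with a measure-preserving map. A *commuting system* $(X,\mu,T_1,\dots,T_d)$ is a probability space with commuting invertible measure-preserving maps. Ergodicity is not assumed.

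A *nilsystem* is a translation $z\mapsto az$ on $G/\Gamma$, where $G$ is a nilpotent Lie group and $\Gamma$ is a cocompact lattice. A *nilsequence* is a sequence $\Psi(a^nz)$ with $\Psi\in C(G/\Gamma)$. As usual we take $G$ connected and simply connected, which does not change the class of nilsequences.

**Definition.** A sequence $(c_n)$ is *$0$-good* if $\mathbb E_{n\le N}c_nb_n$ converges for every nilsequence $(b_n)$. It is *$(k+1)$-good* if, for every system $(Y,\rho,S)$ and every $g\in L^\infty(\rho)$, the sequence $(c_ng(S^ny))_n$ is $k$-good for $\rho$-almost every $y$.

**Theorem A.** *Let $(X,\mu,T_1,T_2)$ be a commuting system and let $f_i\in L^{r_i}(\mu)$, where $1\le r_i\le\infty$ and $1/r_1+1/r_2\le1$. For almost every $x$, the sequence*
$$c_n=f_1(T_1^nx)\,f_2(T_2^nx)$$
*is $k$-good for every $k\ge0$.*

In other words, the averages
$$\mathbb E_{n\le N}\ f_1(T_1^nx)f_2(T_2^nx)\,g_1(S_1^ny_1)\cdots g_k(S_k^ny_k)\,b_n$$
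converge, and the full-measure set for each of $x,y_1,\dots,y_k$ is chosen before the later systems and the nilsequence. We first prove the unweighted case.

**Theorem B.** *For every commuting system $(X,\mu,T_1,T_2)$ and all $f_1,f_2\in L^\infty(\mu)$, the averages $\mathbb E_{n\le N}f_1(T_1^nx)f_2(T_2^nx)$ converge almost everywhere.*

**Corollary C.** *For bounded $f_1,f_2$ and any real $a_1,a_2$, the conclusion of Theorem A holds for $c_n=f_1(T_1^{\lfloor a_1n\rfloor}x)f_2(T_2^{\lfloor a_2n\rfloor}x)$.*

### Previous results

For weights $f(T^nx)$, the return times theorem is due to Bourgain (see [BFKO]). Rudolph [R] proved the multi-term version, and Zorin-Kranich [Z2] added nilsequences.

Suppose next that $T_1,T_2$ are powers of one transformation. Then Theorem B is Bourgain's double recurrence theorem [B]. Its Wiener–Wintner extension is due to Assani, Duncan and Moore [ADM]; see [Z3] for nilsequences. Zorin-Kranich's double return times theorem [Z1] is the case $T_i=T^{a_i}$, $k=1$, $b_n=1$ of Theorem A, for bounded functions. Assani [A] had treated weakly mixing systems earlier. More recently, Krause [K] proved double recurrence along $\lfloor a_1n\rfloor,\lfloor a_2n\rfloor$ for one transformation with one slope rational. Fornal and Krause [FK] proved double recurrence with arithmetic weights.

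For general commuting pairs, norm convergence is due to Conze and Lesigne [CL], and norm-variation estimates are due to Durcik, Kovač, Škreb and Thiele [DKST]. Pointwise convergence was proved for distal systems by Donoso and Sun [DS], and for polynomial iterates of distinct degrees by Kosz, Mirek, Peluse, Wan and Wright [KMPWW].

Two recent OpenAI preprints [O1, O2] give maximal and variational bounds for the triangular Hilbert transform. That operator has the odd kernel $1/t$. An odd kernel sees only $c_n-c_{-n}$, so those bounds do not directly give Theorem B. A third preprint [O3] gives pointwise convergence of multiple averages for powers of a mixing transformation.

### What is new

Theorem A improves [Z1] in two directions.

1. Powers of one transformation are replaced by arbitrary commuting transformations. To my knowledge, even the unweighted statement, Theorem B, was open.
2. One universally quantified system is replaced by any number of them, followed by a nilsequence. To my knowledge, this is new for general systems even when $T_i=T^{a_i}$.

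### Methods and credit

The proof of Theorem B uses the matrix energy method of [O1, O2]. The energy, the matrix inequalities of §2, the heat-flow comparison in §3, and the switching and rescaling device in Proposition 4.1 come from those papers, as does the use of shifted Gaussian centres. We prove everything we need and assume no result from them. Our addition is to extract from the heat flow a family of averaging kernels with no parity restriction, and to show that this family is dense in $L^1(\mathbb R)$.

The passage from Theorem B to Theorem A rests on a necessary and sufficient criterion for an individual point, Theorem 5.2. It is in the spirit of Rudolph's fully generic sequences [R]. It abstracts the self-joining argument of [Z1] and the change of order of quantifiers in [Z2]. Unlike [Z1, Z2], it uses no Host–Kra theory, which is why it applies to commuting transformations.

Apart from textbook facts, we use two published results.

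**Orthogonality criterion** ([BFKO], [LMM, Theorem 4.1]; in this form [Z1, Theorem 1.2]). *Let $(c_n)$ be a bounded real sequence, and let $\underline d$ denote lower density. Suppose that for every $\delta>0$,*
$$\lim_{L\to\infty}\ \inf_{R\ge L}\ \underline d\,\bigl\{h:\ |\mathbb E_{n\le N}c_nc_{n+h}|<\delta\ \text{ for all }L\le N\le R\bigr\}=1. \tag{1.1}$$
*Then $\mathbb E_{n\le N}c_ng(S^ny)\to0$ almost everywhere, for every system $(Y,\rho,S)$ and every $g\in L^\infty(\rho)$.*

**Uniform norm convergence** ([Au, Theorem 1.1]). *For a commuting system and bounded $f_1,\dots,f_d$, there is $L\in L^2(\mu)$ such that*
$$\lim_{H\to\infty}\ \sup_{n\in\mathbb Z}\Bigl\|\mathbb E_{h\le H}\prod_{i=1}^df_i\circ T_i^{n+h}-L\Bigr\|_2=0. \tag{1.2}$$

## 2. Matrix inequalities

All matrices are real, and in §§2–3 the symbol $\|\cdot\|$ denotes the operator norm. For $P\ge0$ and symmetric $K$, put
$$\Phi(P)=\tfrac23\operatorname{tr}P^{3/2},\qquad q(P,K)=\sup_{Y=Y^{\mathsf T}}\bigl(2\operatorname{tr}(KY)-2\operatorname{tr}(P^{1/2}Y^2)\bigr).$$
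In an orthonormal basis in which $P^{1/2}=\operatorname{diag}(s_i)$, completing squares gives
$$q(P,K)=\sum_{i,j}\frac{K_{ij}^2}{s_i+s_j}\in[0,\infty],\qquad\text{with }0/0=0. \tag{2.1}$$

**Lemma 2.1.**

(a) *If $P\ge cP'\ge0$ with $c>0$, then $q(P,K)\le c^{-1/2}q(P',K)$.*

(b) *For $2\times2$ block matrices, $q(P_{11},K_{11})+q(P_{22},K_{22})\le q(P,K)$.*

(c) *If $P=RR^{\mathsf T}$ and $K=RDR^{\mathsf T}$ with $D$ symmetric, then*
$$|\operatorname{tr}(P^{1/2}K)|\le\tfrac32\|D\|\Phi(P),\qquad q(P,K)\le\|D\|^2\Phi(P).$$

(d) *For symmetric $M,B_0,B_1,B_2$,*
$$|\operatorname{tr}(B_0MB_1MB_2M)|\le2\max_v\|B_v\|\sum_{v=0}^2q(M^2,MB_vM).$$

*Proof.* (a) This follows from the definition of $q$ and the operator monotonicity of the square root.

(b) Restrict the supremum to block diagonal $Y$. Since $((P^{1/2})_{ii})^2\le P_{ii}$, we have $(P^{1/2})_{ii}\le(P_{ii})^{1/2}$, and the claim follows.

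(c) The singular value decomposition gives $K_{ij}=s_is_jD'_{ij}$ with $D'$ symmetric and $\|D'\|\le\|D\|$. The first bound follows at once. For the second, use $s_i^2s_j^2/(s_i+s_j)\le(s_i^3+s_j^3)/4$ and $\sum_j(D'_{ij})^2\le\|D\|^2$.

(d) Diagonalize $M$, ordering its eigenvalues so that $|\lambda_1|\le|\lambda_2|\le\cdots$. Put
$$q_v=q(M^2,MB_vM),\qquad b_v(i)=\Bigl(\sum_{j\le i}\lambda_j^2(B_v)_{ij}^2\Bigr)^{1/2}.$$
By (2.1), $\sum_i|\lambda_i|b_v(i)^2\le2q_v$. The trace equals
$$\sum_{i,j,k}\lambda_i\lambda_j\lambda_k(B_0)_{ij}(B_1)_{jk}(B_2)_{ki}.$$
Split the triples into the classes $\{j,k\le i\}$, $\{i<j,\ k\le j\}$ and $\{i,j<k\}$.

In the first class, fix $i$. The sum over $j,k$ is $\lambda_i$ times the bilinear form of $B_1$, evaluated on vectors of lengths $b_0(i)$ and $b_2(i)$. So this class contributes at most
$$\|B_1\|\sum_i|\lambda_i|b_0(i)b_2(i)\le\|B_1\|(q_0+q_2).$$
Fixing $j$ or $k$ instead bounds the other two classes by $\|B_2\|(q_0+q_1)$ and $\|B_0\|(q_1+q_2)$. ∎

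**Lemma 2.2.**

(a) *On the cone of positive semidefinite matrices with a fixed range, $\Phi$ is smooth, and*
$$d\Phi_P(K)=\operatorname{tr}(P^{1/2}K),\qquad d^2\Phi_P(K,K)=q(P,K).$$

(b) *The function $R\mapsto\Phi(RR^{\mathsf T})$ is $C^1$ on the space of all matrices of a given size. Its derivative in the entry $R_{ij}$ has modulus at most $2\,|\mathrm{row}_iR|\,|\mathrm{col}_jR|$, where $|\cdot|$ is Euclidean length.*

*Proof.* (a) Restrict to the range, so that $P>0$. The derivative $U$ of $P^{1/2}$ in the direction $K$ solves $P^{1/2}U+UP^{1/2}=K$. Thus $U_{ij}=K_{ij}/(s_i+s_j)$. It follows that $d\Phi_P(K)=2\operatorname{tr}(PU)=\operatorname{tr}(P^{1/2}K)$, and then $d^2\Phi_P(K,K)=\operatorname{tr}(UK)=q(P,K)$.

(b) By (a), the gradient of $\Phi(RR^{\mathsf T}+\varepsilon\,\mathrm{Id})$ is $2(RR^{\mathsf T}+\varepsilon\,\mathrm{Id})^{1/2}R$. As $\varepsilon\downarrow0$, it converges locally uniformly to $2(RR^{\mathsf T})^{1/2}R$. The $i$-th rows of $(RR^{\mathsf T})^{1/2}$ and $R$ have the same length. Now apply Cauchy–Schwarz. ∎

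## 3. The heat flow

Let $\gamma_t(s)=(2\pi t)^{-1/2}e^{-s^2/(2t)}$. For $t\ge1$ and real $s$ we have $\sum_{n\in\mathbb Z}\gamma_t(n-s)\le2$. In this section $(u,v,w)$ denotes a permutation of $(0,1,2)$.

Fix a finite set $I\subset\mathbb Z$ and arrays $F_{uv}=F_{vu}^{\mathsf T}:I\times I\to[-1,1]$. Constants $C$ do not depend on $I$ or on the arrays. Let
$$\alpha=(\alpha_0,\alpha_1,\alpha_2)\in\{(4,5,5),\ (5,4,5),\ (5,5,4)\}.$$
For $t\ge1$ and $p=(p_0,p_1,p_2)\in\mathbb R^3$, define
$$W_v=\operatorname{diag}\bigl(\gamma_{\alpha_vt}(n-p_v)\bigr)_{n\in I},\qquad D_v=\operatorname{diag}\Bigl(\frac{n-p_v}{\alpha_vt}\Bigr)_{n\in I},$$
$$A_{uv}=W_u^{1/2}F_{uv}W_v^{1/2},\qquad R_v=[\,A_{vu}\ \ A_{vw}\,],$$
$$P_v=R_vR_v^{\mathsf T},\qquad Q_v=R_v^{\mathsf T}R_v,$$
$$e_v=\Phi(P_v)=\Phi(Q_v),\qquad J_v=q(Q_v,R_v^{\mathsf T}D_vR_v).$$
Finally, put
$$dm_t(p)=\gamma_t(p_0+p_1+p_2)\,dp,\qquad E(t)=\int_{\mathbb R^3}\sum_ve_v\,dm_t.$$
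We add a superscript $\alpha$ when the choice of $\alpha$ matters.

**Lemma 3.1.** *For $t\ge1$:*

(a) $0\le E(t)\le C|I|^2$.

(b) *If all entries of $F_{20}=F_{02}^{\mathsf T}$ have modulus at most $\eta\le1$, then the derivative of $E(t)$ in any one of these entries has modulus at most $C\eta$.*

(c) $E'(t)\le-\frac14\int\sum_vJ_v\,dm_t$.

*Proof.* Write $W_v(n)$ for the diagonal entries of $W_v$. Integrating first in $p_w$ gives
$$\int W_u(n)W_v(n')\,dm_t=1. \tag{3.1}$$

(a) We have $\|R_v\|_{\mathrm{HS}}^2\le8$, so
$$e_v\le\|R_v\|_{\mathrm{HS}}^3\le3\sum_{n,n'\in I}W_v(n)\bigl(W_u(n')+W_w(n')\bigr). \tag{3.2}$$
Now apply (3.1).

(b) The entry $F_{02}(n,n')$ occurs once in $R_0$, multiplied by $(W_0(n)W_2(n'))^{1/2}$. Its row has squared length at most $4W_0(n)$. Its column has squared length at most $2\eta^2W_2(n')$. By Lemma 2.2(b), the derivative of $e_0$ has modulus at most $C\eta W_0(n)W_2(n')$. The same holds for $e_2$, and $e_1$ does not depend on this entry. Apply (3.1).

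(c) The matrix $P_v$ has constant rank and depends smoothly on the three centres and the three variances. So $e_v$ is smooth in these variables, as one sees from a contour integral around the nonzero spectrum.

When $W_v$ is fixed, $P_v$ has fixed range and is linear in the pair $(W_u,W_w)$. When $W_u,W_w$ are fixed, $Q_v$ has fixed range and is linear in $W_v$. Also
$$\partial_{p_i}W_i=D_iW_i,\qquad 2\partial_tW_i=\alpha_i\partial_{p_i}^2W_i.$$
Put $J_{vu}=q(P_v,A_{vu}D_uA_{uv})$. Apply Lemma 2.2(a) and the chain rule, using $Q_v$ when $W_v$ varies and $P_v$ when $W_u,W_w$ vary. This gives
$$2\partial_te_v=\sum_{i=0}^2\alpha_i\partial_{p_i}^2e_v-\alpha_vJ_v-\alpha_uJ_{vu}-\alpha_wJ_{vw}. \tag{3.3}$$
Since $\partial_{p_u}\partial_{p_w}P_v=0$ and $d^2\Phi$ is positive semidefinite,
$$|\partial_{p_u}\partial_{p_w}e_v|=|d^2\Phi_{P_v}(\partial_{p_u}P_v,\partial_{p_w}P_v)|\le\tfrac12(J_{vu}+J_{vw}). \tag{3.4}$$

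By Lemma 2.1(c), the first derivatives of $e_v$ and all terms in (3.3) and (3.4) are $O_I((1+|p|^2)e_v)$. By (3.2), the function $e_v\,\gamma_t(p_0+p_1+p_2)$ has Gaussian decay on $\mathbb R^3$, locally uniformly in $t$. We may therefore differentiate under the integral and integrate by parts. For each $i$,
$$Z_v:=\int e_v\,\gamma_t''(p_0+p_1+p_2)\,dp=\int\partial_{p_i}^2e_v\,dm_t=\int\partial_{p_u}\partial_{p_w}e_v\,dm_t.$$
Since $\sum_i\alpha_i=14$ and $2\partial_t\gamma_t=\gamma_t''$, equation (3.3) gives
$$2\frac d{dt}\int e_v\,dm_t=15Z_v-\int(\alpha_vJ_v+\alpha_uJ_{vu}+\alpha_wJ_{vw})\,dm_t.$$
Bound $Z_v$ using (3.4), sum over $v$, and regroup:
$$2E'(t)\le\sum_u\int\Bigl[\bigl(\tfrac{15}2-\alpha_u\bigr)(J_{vu}+J_{wu})-\alpha_uJ_u\Bigr]dm_t. \tag{3.5}$$

We have $P_v\ge A_{vu}A_{uv}$, so Lemma 2.1(a) gives
$$J_{vu}\le q(A_{vu}A_{uv},\,A_{vu}D_uA_{uv}).$$
The two matrices on the right are the diagonal blocks indexed by $v$ of $Q_u$ and of $R_u^{\mathsf T}D_uR_u$. Lemma 2.1(b) therefore yields $J_{vu}+J_{wu}\le J_u$. Since $4\le\alpha_u\le5$, the bracket in (3.5) is at most $(\frac{15}2-2\alpha_u)J_u\le-\frac12J_u$. ∎

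Let $\mathcal E=\sum_\alpha E^\alpha$, summed over the three choices of $\alpha$. For a function $\psi$ on $\mathbb R$, write $\psi_{[r]}(s)=r^{-1}\psi(s/r)$.

**Lemma 3.2.** *Let $\beta\in C_c^\infty(\mathbb R)$ and $\psi=\gamma_{12}'''*\beta$. For $t\ge1$,*
$$\frac1t\Bigl|\sum_{n_0,n_1,n_2\in I}F_{01}(n_0,n_1)F_{12}(n_1,n_2)F_{20}(n_2,n_0)\,\psi_{[\sqrt t]}(n_0+n_1+n_2)\Bigr|\le-C_\beta\,\mathcal E'(t).$$

*Proof.* Put
$$\Theta(t,p)=\sum_{n_0,n_1,n_2\in I}F_{01}(n_0,n_1)F_{12}(n_1,n_2)F_{20}(n_2,n_0)\prod_{v=0}^2\gamma_{4t}'(n_v-p_v).$$
We introduce matrices indexed by $\{0,1,2\}\times I$.

- $\mathbf F$ has off-diagonal blocks $F_{uv}$ and zero diagonal blocks.
- $V$ is diagonal, with entry $\gamma_{5t}(n-p_v)$ at $(v,n)$, and $M=V^{1/2}\mathbf FV^{1/2}$.
- $B_v$ is diagonal, with entry $\gamma_{4t}'(n-p_v)/\gamma_{5t}(n-p_v)$ at $(v,n)$, and vanishes outside block $v$.

Then $\|B_v\|\le Ct^{-1/2}$ and $\Theta=\operatorname{tr}(B_0MB_1MB_2M)$.

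Given $v$, take the $\alpha$ with $\alpha_v=4$, and extend $Q_v$ and $R_v^{\mathsf T}D_vR_v$ by zero on block $v$. Then
$$MB_vM=-R_v^{\mathsf T}D_vR_v,\qquad M^2\ge\sqrt{4/5}\;Q_v.$$
The inequality holds because $\gamma_{5t}\ge\sqrt{4/5}\,\gamma_{4t}$. Parts (a) and (d) of Lemma 2.1 now give
$$t^{1/2}|\Theta(t,p)|\le C\sum_\alpha\sum_vJ_v^\alpha. \tag{3.6}$$

Since $\gamma_{4t}'*\gamma_{4t}'*\gamma_{4t}'*\beta_{[\sqrt t]}=t^{-3/2}\psi_{[\sqrt t]}$, the left side of the asserted inequality equals
$$t^{1/2}\Bigl|\int_{\mathbb R^3}\Theta(t,p)\,\beta_{[\sqrt t]}(p_0+p_1+p_2)\,dp\Bigr|.$$
We have $|\beta_{[\sqrt t]}|\le C_\beta\gamma_t$. Apply (3.6) and Lemma 3.1(c). ∎

## 4. Proof of Theorem B

Let $\mathcal K$ be the linear space of real Schwartz functions $\varphi$ such that
$$s\,\varphi(s)=(\gamma_{12}''*\beta)(s)\quad\text{for some real }\beta\in C_c^\infty(\mathbb R).$$
For such $\varphi$, put $\psi=(s\varphi)'=\gamma_{12}'''*\beta$. Then
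$$\partial_t\varphi_{[\sqrt t]}=-\frac1{2t}\,\psi_{[\sqrt t]}. \tag{4.1}$$
For a finite nonempty set $\mathcal T\subset[1,\infty)$, an integer $m\ge1$ and a real family $(a_t)$, put
$$V_{m,\mathcal T}(a)=\max_{t_0\le\dots\le t_m\text{ in }\mathcal T}\ \sum_{j=1}^m|a_{t_j}-a_{t_{j-1}}|.$$

**Proposition 4.1.** *Let $\varphi\in\mathcal K$ and $F_{01},F_{12}:I^2\to[-1,1]$, and set*
$$a_t(n_0,n_2)=\sum_{n_1\in I}F_{01}(n_0,n_1)F_{12}(n_1,n_2)\,\varphi_{[\sqrt t]}(n_0+n_1+n_2).$$
*Then*
$$\sum_{n_0,n_2\in I}V_{m,\mathcal T}\bigl(a(n_0,n_2)\bigr)\le C_\varphi\sqrt m\,|I|^2.$$

*Proof.* Let $\eta=m^{-1/2}$. For each pair $(n_0,n_2)$ choose maximizing times $t_0\le\dots\le t_m$, which depend on the pair. Define
$$F_{20}^t(n_2,n_0)=\eta\operatorname{sgn}\bigl(a_{t_j}(n_0,n_2)-a_{t_{j-1}}(n_0,n_2)\bigr)\quad\text{for }t_{j-1}\le t<t_j,$$
and let this entry be zero for all other $t$.

Compute $\mathcal E(t)$ using the arrays $F_{01},F_{12},F_{20}^t$. The third array is locally constant off $\mathcal T$, so Lemma 3.2 applies there. By (4.1),
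$$\eta\sum_{n_0,n_2}V_{m,\mathcal T}\bigl(a(n_0,n_2)\bigr)=\int_1^{\max\mathcal T}\sum_{n_0,n_2}F_{20}^t(n_2,n_0)\,\partial_ta_t(n_0,n_2)\,dt\le C_\varphi\int_1^{\max\mathcal T}\bigl(-\mathcal E'(t)\bigr)\,dt.$$
Since $\mathcal E\ge0$, the last integral is at most $\mathcal E(1)$ plus the sum of the moduli of the jumps of $\mathcal E$.

Each entry of $F_{20}^t$ has total variation at most $2m\eta$ in $t$. At each jump, apply Lemma 3.1(b) along the segment joining the old array to the new one. This shows that the jumps of $\mathcal E$ total at most $C\eta\cdot2m\eta\,|I|^2=2C|I|^2$. Lemma 3.1(a) gives $\mathcal E(1)\le C|I|^2$. Divide by $\eta$. ∎

**Lemma 4.2.** *The space $\mathcal K$ is dense in real $L^1(\mathbb R)$.*

*Proof.* Suppose that $b\in L^\infty(\mathbb R)$ annihilates $\mathcal K$. Define a tempered distribution by
$$\ell(h)=\int b(s)\,\frac{h(s)-h(0)e^{-s^2}}s\,ds.$$
Then $s\ell=b$.

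Let $h=\gamma_{12}''*\beta$ with $\beta\in C_c^\infty$ real. If $h(0)=0$, then $h(s)/s$ belongs to $\mathcal K$, so $\ell(h)=0$. By linear algebra, there is a constant $c$ such that $\ell-c\delta_0$ vanishes on all of $\gamma_{12}''*C_c^\infty$. This says that $(\ell-c\delta_0)''*\gamma_{12}=0$.

The Fourier transform of $\gamma_{12}$ has no zeros, so $(\ell-c\delta_0)''=0$. Hence $\ell-c\delta_0=c_0+c_1s$ for some constants $c_0,c_1$. Multiplying by $s$ gives $b=c_0s+c_1s^2$. Since $b$ is bounded, $b=0$. The Hahn–Banach theorem completes the proof. ∎

*Proof of Theorem B.* We may assume that $f_1,f_2$ take values in $[-1,1]$. For $\varphi\in\mathcal K$ put
$$\mathcal A_t^\varphi(x)=\sum_{n\in\mathbb Z}\varphi_{[\sqrt t]}(n)\,f_1(T_1^nx)f_2(T_2^nx).$$
Fix $x$ and a positive integer $L$. Apply Proposition 4.1 with $I=[-3L,3L]\cap\mathbb Z$ and
$$F_{01}(n_0,n_1)=f_1(T_1^{n_0+n_1}T_2^{-n_0}x),\qquad F_{12}(n_1,n_2)=f_2(T_1^{-n_2}T_2^{n_1+n_2}x).$$
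For $|n_0|,|n_2|\le L$, the substitution $n=n_0+n_1+n_2$ gives
$$\bigl|a_t(n_0,n_2)-\mathcal A_t^\varphi(T_1^{-n_2}T_2^{-n_0}x)\bigr|\le\sum_{|n|>L}|\varphi_{[\sqrt t]}(n)|.$$
Keep only these pairs $(n_0,n_2)$ in Proposition 4.1. Integrate in $x$, divide by $(2L+1)^2$, and let $L\to\infty$ with $m$ and $\mathcal T$ fixed. We obtain
$$\int V_{m,\mathcal T}\bigl(\mathcal A^\varphi(x)\bigr)\,d\mu(x)\le9C_\varphi\sqrt m.$$

Now let $\mathcal T$ increase to $\mathbb N$. For $\varepsilon>0$, let $X_\varepsilon$ be the set where the upper and lower limits of $(\mathcal A_t^\varphi)_{t\in\mathbb N}$ differ by more than $\varepsilon$. Monotone convergence gives $m\varepsilon\,\mu(X_\varepsilon)\le9C_\varphi\sqrt m$ for every $m$, so $\mu(X_\varepsilon)=0$. In particular, $\mathcal A_{N^2}^\varphi$ converges almost everywhere.

Finally, convergence of Riemann sums gives, for every $x$,
$$\limsup_{N\to\infty}\bigl|\mathbb E_{n\le N}f_1(T_1^nx)f_2(T_2^nx)-\mathcal A_{N^2}^\varphi(x)\bigr|\le\|\mathbf 1_{(0,1]}-\varphi\|_{L^1(\mathbb R)}.$$
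By Lemma 4.2, the right side tends to zero along a sequence of $\varphi\in\mathcal K$. So the Cesàro averages form a Cauchy sequence almost everywhere. ∎

## 5. A criterion for multi-term return times

A *compact system* $(\Omega,\tau)$ is a compact metric space with a continuous self-map. Products carry the product map. A point $\omega$ is *generic* if $\mathbb E_{n\le N}\delta_{\tau^n\omega}$ converges weakly. Its limit $\nu_\omega$ is then an invariant probability measure.

Define classes of points, in all compact systems at once, as follows.

- $\omega\in\mathcal G_0$ if $\omega$ is generic and $\nu_\omega$ is ergodic.
- $\omega\in\mathcal G_{k+1}$ if $\omega\in\mathcal G_0$ and $(\omega,\xi)\in\mathcal G_k$ for $\nu_\omega$-almost every $\xi$.

Put $\mathcal G_\infty=\bigcap_k\mathcal G_k$. By Birkhoff's theorem and the ergodic decomposition, $\mathcal G_0$ has full measure for every invariant probability measure.

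**Lemma 5.1.** *In each compact system the sets $\mathcal G_k$ are Borel and decrease with $k$. If $\pi$ is a continuous equivariant map, then $\omega\in\mathcal G_k$ implies $\pi\omega\in\mathcal G_k$. The converse holds if $\pi$ is injective.*

*Proof.* The generic points form a Borel set on which $\omega\mapsto\nu_\omega$ is Borel, and the ergodic measures form a Borel set. Also $\nu_{\pi\omega}=\pi_*\nu_\omega$, and an injective $\pi$ is a homeomorphism onto a closed invariant set. This gives the case $k=0$.

All the assertions now follow by induction, applied to $\Omega\times\Omega$ and $\pi\times\pi$. For measurability, use that $\omega\mapsto\nu_\omega\{\xi:(\omega,\xi)\in B\}$ is Borel for each Borel set $B$. ∎

**Theorem 5.2.** *Let $k\ge0$. A point $\omega$ belongs to $\mathcal G_{k+1}$ if and only if, for every compact system $(Y,S)$ and every invariant probability measure $\rho$ on $Y$,*
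$$(\omega,y)\in\mathcal G_k\quad\text{for }\rho\text{-almost every }y.$$

For the "if" direction, take $Y$ to be a point to get $\omega\in\mathcal G_0$, and then take $(Y,\rho)=(\Omega,\nu_\omega)$. The rest of this section proves the "only if" direction.

### Sequences attached to a generic point

For bounded sequences, write
$$\|a\|_B=\limsup_{N\to\infty}\bigl(\mathbb E_{n\le N}|a_n|^2\bigr)^{1/2},\qquad(\mathrm{Av}_Ha)_n=\mathbb E_{h\le H}a_{n+h}.$$
Call $a$ *steady* if $\|\mathrm{Av}_Ha-L\|_B\to0$ as $H\to\infty$, for some constant $L$. In that case $\mathbb E_{n\le N}a_n\to L$, so $|L|\le\|a\|_B$. Since $\mathrm{Av}_H$ is a contraction for $\|\cdot\|_B$, the steady sequences form a $\|\cdot\|_B$-closed subspace of $\ell^\infty$.

Write $\phi[\omega]=(\phi(\tau^n\omega))_{n\ge1}$. Let $\omega$ be generic and put $\nu=\nu_\omega$. Then $\|\psi[\omega]\|_B=\|\psi\|_{L^2(\nu)}$ for continuous $\psi$. We say that a bounded sequence $a$ *represents* $\phi\in L^\infty(\nu)$ if there are continuous $\psi_j$ such that
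$$\psi_j\to\phi\text{ in }L^2(\nu),\qquad\|a-\psi_j[\omega]\|_B\to0.$$
The second condition then holds for every sequence of continuous functions that satisfies the first.

Every $\phi\in L^\infty(\nu)$ has a representative, which is real if $\phi$ is real. To see this, choose uniformly bounded continuous $\psi_j$, real if $\phi$ is, with $\|\psi_j-\phi\|_2\le2^{-j}$. Put $d^j=(\psi_{j+1}-\psi_j)[\omega]$. Choose $N_1<N_2<\cdots$ so that $\mathbb E_{n\le N}|d_n^j|^2\le4^{1-j}$ for all $N>N_j$. Set
$$a_n=\psi_1(\tau^n\omega)+\sum_jd_n^j\,\mathbf 1_{n>N_j}.$$
The sum telescopes, so $a$ is bounded. The triangle inequality gives $\|a-\psi_j[\omega]\|_B\le2^{2-j}$.

The following properties pass from continuous functions to representatives by approximation.

- If $a$ represents $\phi$, then $\mathbb E_{n\le N}a_n\to\int\phi\,d\nu$ and $\|a\|_B=\|\phi\|_2$. Moreover, $(a_{n+1})_n$ represents $\phi\circ\tau$.
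- If $a^i$ represents $\phi_i$ for $1\le i\le l$ and $\Psi$ is Lipschitz, then $\Psi(a^1,\dots,a^l)$ represents $\Psi(\phi_1,\dots,\phi_l)$.

In particular, if $a$ represents $\phi$ and $\mathcal I$ is the invariant $\sigma$-algebra, the mean ergodic theorem gives
$$\|\mathrm{Av}_Ha-L\|_B=\|\mathbb E_{h\le H}\phi\circ\tau^h-L\|_{L^2(\nu)}\ \xrightarrow[H\to\infty]{}\ \|\mathbb E_\nu(\phi\mid\mathcal I)-L\|_{L^2(\nu)}. \tag{5.1}$$
It follows that an arbitrary point $\omega$ lies in $\mathcal G_0$ if and only if $\phi[\omega]$ is steady for every $\phi$ in a set with dense linear span in $C(\Omega)$.

### Proof of Theorem 5.2 for $k=0$

Let $\omega\in\mathcal G_1$ and $\nu=\nu_\omega$. Fix $(Y,S,\rho)$.

*Step 1: eigenfunctions are represented by exponentials.* Let $\chi\circ\tau=\theta\chi$ with $|\theta|=1$. By ergodicity we may normalize so that $|\chi|=1$. Take continuous $\psi_j\to\chi$ in $L^2(\nu)$. Almost every $\xi$ has all of the following properties:

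- $(\omega,\xi)\in\mathcal G_0$ and $\nu_\xi=\nu$;
- $\chi(\tau^n\xi)=\theta^n\chi(\xi)$ for all $n\ge1$;
- $\|(\psi_j-\chi)[\xi]\|_B=\|\psi_j-\chi\|_2$ for all $j$.

Fix such a $\xi$. The measure $\lambda=\nu_{(\omega,\xi)}$ is ergodic and both its marginals are $\nu$. So the invariant function $\chi\otimes\bar\chi$ is $\lambda$-almost everywhere equal to a constant $\zeta$ of modulus one. Therefore
$$\|\psi_j[\omega]-\zeta\psi_j[\xi]\|_B=\|\psi_j\otimes1-\zeta\,(1\otimes\psi_j)\|_{L^2(\lambda)}\le2\|\psi_j-\chi\|_2.$$
Hence $(\zeta\chi(\xi)\theta^n)_n$ represents $\chi$.

*Step 2: the Kronecker part.* Let $\phi\in C(\Omega)$ be real and let $g\in C(Y)$. Write $\phi=\phi'+\phi''$, where $\phi'$ is the conditional expectation onto the Kronecker factor of $\nu$. Both parts are real and bounded. The function $\phi'$ lies in the closed span of the eigenfunctions, and $\phi''$ is orthogonal to them. Correspondingly, write $\phi[\omega]=a+c$, where the real sequences $a$ and $c$ represent $\phi'$ and $\phi''$.

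By Step 1, $a$ is a $\|\cdot\|_B$-limit of trigonometric polynomials. For fixed $\theta$, the sequence $(\theta^ng(S^ny))_n$ is steady for almost every $y$. This is because $\mathcal G_0$ has full measure in the product of $Y$ with the circle rotation by $\theta$. Only countably many $\theta$ are needed, so $(a_ng(S^ny))_n$ is steady for almost every $y$.

*Step 3: the sequence $c$ satisfies (1.1).* For every $\theta$ of modulus one, the mean ergodic theorem gives
$$\bigl\|\mathrm{Av}_H\bigl((c_n\theta^n)_n\bigr)\bigr\|_B=\|\mathbb E_{h\le H}\theta^h\phi''\circ\tau^h\|_{L^2(\nu)}\longrightarrow0. \tag{5.2}$$
Thus $\mathbb E_{n\le N}c_n\theta^n\to0$ for every such $\theta$. By the spectral theorem and bounded convergence, the functions
$$u_N(\xi)=\mathbb E_{n\le N}c_n\phi''(\tau^n\xi)$$
tend to zero in $L^2(\nu)$.

Take uniformly bounded continuous $\psi_j\to\phi''$ in $L^2(\nu)$. By Birkhoff's theorem, for almost every $\xi$ the sequence $c\cdot\phi''[\xi]$ is the $\|\cdot\|_B$-limit of the sequences $\psi_j[\omega]\cdot\psi_j[\xi]$. These are steady whenever $(\omega,\xi)\in\mathcal G_0$, which holds for almost every $\xi$. So $u_N$ converges almost everywhere, and the limit must be zero.

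Given $\delta>0$, choose a Lipschitz function $\kappa:\mathbb R\to[0,1]$ that equals $1$ on $[-\delta/2,\delta/2]$ and vanishes outside $(-\delta,\delta)$. The sequence
$$h\longmapsto\prod_{N=L}^R\kappa\bigl(\mathbb E_{n\le N}c_nc_{n+h}\bigr)$$
represents $\prod_{N=L}^R\kappa(u_N)$. The lower density in (1.1) is therefore at least
$$\int\prod_{N=L}^R\kappa(u_N)\,d\nu\ \ge\ \nu\Bigl\{\sup_{N\ge L}|u_N|\le\delta/2\Bigr\}.$$
The right side does not depend on $R$ and tends to $1$ as $L\to\infty$. By the orthogonality criterion, $\mathbb E_{n\le N}c_ng(S^ny)\to0$ for almost every $y$.

*Step 4: ergodicity.* Apply Steps 2 and 3 to countable dense families of $\phi$ and $g$. They show that $(\omega,y)$ is generic for almost every $y$. Write $\lambda_y=\nu_{(\omega,y)}$. Its first marginal is $\nu$. Testing on functions $\phi\otimes g$ and using the invariance of $\rho$ gives
$$\int\lambda_y\,d\rho(y)=\nu\otimes\rho.$$

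Relative to the generic point $(\omega,y)$, the sequence $c\cdot g[y]$ represents $\phi''\otimes g$. By (5.1), the quantity $\|\mathrm{Av}_H(c\cdot g[y])\|_B$ has a limit as $H\to\infty$. If $\sigma_g$ is the spectral measure of $g$, then
$$\begin{aligned}\int\|\mathrm{Av}_H(c\cdot g[y])\|_B^2\,d\rho(y)&=\bigl\|\mathbb E_{h\le H}(\phi''\circ\tau^h)\otimes(g\circ S^h)\bigr\|_{L^2(\nu\otimes\rho)}^2\\&=\int\|\mathbb E_{h\le H}\theta^h\phi''\circ\tau^h\|_{L^2(\nu)}^2\,d\sigma_g(\theta).\end{aligned}$$
This tends to zero by (5.2). So $c\cdot g[y]$ is steady for almost every $y$. Together with Step 2, this shows that $\phi[\omega]\cdot g[y]$ is steady for almost every $y$. Using the countable dense families again, we get $(\omega,y)\in\mathcal G_0$ for almost every $y$. ∎

### The inductive step

Let $k\ge1$, assume the theorem for $k-1$, and let $\omega\in\mathcal G_{k+1}$. By the case already proved, $(\omega,y)\in\mathcal G_0$ for almost every $y$. On $Y\times\Omega\times Y$, with coordinates $(y,\xi,y')$, consider the measure
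$$\Lambda=\int\delta_y\otimes\nu_{(\omega,y)}\,d\rho(y)=\lim_{N\to\infty}\mathbb E_{n\le N}\int\delta_{(y,\,\tau^n\omega,\,S^ny)}\,d\rho(y).$$
Each measure in the average is invariant under $S\times\mathrm{id}\times S$, so $\Lambda$ is too. Its marginal on $\Omega$ is $\nu_\omega$. By uniqueness of disintegration, the conditional law $\Lambda_\xi$ of $(y,y')$ given $\xi$ is $S\times S$-invariant for $\nu_\omega$-almost every $\xi$.

For almost every $\xi$ we also have $(\omega,\xi)\in\mathcal G_k$. Apply the inductive hypothesis to this point and to the system $(Y^2,S\times S,\Lambda_\xi)$. It gives
$$(\omega,\xi,y,y')\in\mathcal G_{k-1}\quad\text{for }\Lambda_\xi\text{-almost every }(y,y').$$
Since $\mathcal G_{k-1}$ is Borel, this holds $\Lambda$-almost everywhere.

Now disintegrate $\Lambda$ over $y$ instead, and permute the coordinates. For almost every $y$, we find that $((\omega,y),(\xi,y'))\in\mathcal G_{k-1}$ for $\nu_{(\omega,y)}$-almost every $(\xi,y')$. This says that $(\omega,y)\in\mathcal G_k$. ∎

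## 6. Points of $\mathcal G_\infty$ give good weights

**Lemma 6.1.** *If $\omega\in\mathcal G_\infty$, then $(\omega,z)\in\mathcal G_\infty$ for every point $z$ of every nilsystem.*

*Proof.* We induct on the nilpotency step $s$, using the standard relative square of a nilmanifold (see [GT, §7]). The case $s=0$ is trivial.

Let $Z=G/\Gamma$, with translation by $a$, and let $(G_j)$ be the lower central series of $G$. After conjugating $\Gamma$, we may assume that $z=\Gamma$. Theorem 5.2, applied with Haar measure for all $k$, provides $g\in G$ with $(\omega,g\Gamma)\in\mathcal G_\infty$. Put
$$G^\square=\{(u,v)\in G^2:u^{-1}v\in G_2\},\qquad\Gamma^\square=G^\square\cap\Gamma^2,\qquad N=\{(u,u):u\in G_s\}.$$
Since $\Gamma\cap G_j$ is cocompact in $G_j$, both $Z^\square=G^\square/\Gamma^\square$ and $Z'=G^\square/(N\Gamma^\square)$ are nilmanifolds. The $j$-th term of the lower central series of $G^\square$ lies in $\{(u,v)\in G_j^2:u^{-1}v\in G_{j+1}\}$. Hence $G^\square/N$ has step at most $s-1$.

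Let $(a,g^{-1}ag)\in G^\square$ act on $Z^\square$ and $Z'$. The map
$$\pi:Z^\square\to Z\times Z',\qquad(u,v)\Gamma^\square\longmapsto\bigl(gv\Gamma,\ (u,v)N\Gamma^\square\bigr)$$
is continuous and equivariant. It is also injective. Indeed, two points with the same image in $Z'$ differ by a central element $(h,h)\in N$, and equality of their images in $Z$ forces $h\in\Gamma$.

Let $o$ be the identity coset in $Z^\square$. The inductive hypothesis, applied to $(\omega,g\Gamma)$ and $Z'$, gives $(\omega,\pi o)\in\mathcal G_\infty$. By Lemma 5.1, $(\omega,o)\in\mathcal G_\infty$. The equivariant map $(u,v)\Gamma^\square\mapsto u\Gamma$ sends $o$ to $z$, so $(\omega,z)\in\mathcal G_\infty$. ∎

**Proposition 6.2.** *If $\omega\in\mathcal G_\infty$ and $\phi$ is continuous, then $\phi[\omega]$ is $k$-good for every $k$.*

*Proof.* We induct on $k$, for all $\omega$ and $\phi$ at once. The case $k=0$ follows from Lemma 6.1.

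For the inductive step, take a system $(Y,\rho,S)$ and a function $g$ with values in the closed unit disc $\mathbb D$. Push $\rho$ forward to the shift on $\mathbb D^{\{0,1,2,\dots\}}$ by $y\mapsto(g(S^ny))_{n\ge0}$. This reduces us to a compact system and a continuous $g$. By Theorem 5.2, $(\omega,y)\in\mathcal G_\infty$ for almost every $y$. Apply the inductive hypothesis to this point and the function $\phi\otimes g$. ∎

## 7. Proofs of Theorem A and Corollary C

Call a commuting system $\mathbf X=(X,\mu,T_1,\dots,T_d)$ *compact* if $X$ is a compact metric space, $\mu$ is a Borel measure, and the $T_i$ are homeomorphisms. Its *Furstenberg self-joining* $\tilde{\mathbf X}$ is the space $\tilde X=X\times X^d$ with the measure
$$\tilde\mu=\lim_{N\to\infty}\mathbb E_{n\le N}(\mathrm{id},T_1^n,\dots,T_d^n)_*\mu$$
and the maps $\tilde T_i=T_i\times\dots\times T_i$. The limit exists by (1.2). By commutativity, each $\tilde T_i$ preserves each measure in the average. So $\tilde{\mathbf X}$ is again a compact commuting system.

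**Proposition 7.1.** *Let $\mathcal C$ be a class of compact commuting systems with $d$ transformations that is closed under $\mathbf X\mapsto\tilde{\mathbf X}$. Suppose that in every member of $\mathcal C$ the averages $\mathbb E_{n\le N}\prod_if_i(T_i^nx)$ converge almost everywhere for all continuous $f_i$.*

*Then in every member of $\mathcal C$, for almost every $x$, the point $\Delta x=(x,\dots,x)$ of the compact system $(X^d,T_1\times\dots\times T_d)$ belongs to $\mathcal G_\infty$.*

*Proof.* We show by induction on $k$, for all members of $\mathcal C$ at once, that $\Delta x\in\mathcal G_k$ almost everywhere.

By the hypothesis and the Stone–Weierstrass theorem, $\Delta x$ is generic for almost every $x$. Fix continuous $f_i$, put $c_n(x)=\prod_if_i(T_i^nx)$, and let $L$ be as in (1.2). When $\Delta x$ is generic, the upper limit defining $\|\mathrm{Av}_Hc(x)-L(x)\|_B$ is a limit. Fatou's lemma therefore gives
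$$\int\|\mathrm{Av}_Hc(x)-L(x)\|_B^2\,d\mu(x)\le\sup_n\|\mathbb E_{h\le H}c_{n+h}-L\|_2^2\longrightarrow0.$$
By (5.1), the integrand has a limit as $H\to\infty$, and this limit must vanish almost everywhere. So $c(x)$ is steady for almost every $x$. Letting the $f_i$ range over a countable dense set proves the case $k=0$.

Assume the claim for $k$ and apply it to $\tilde{\mathbf X}$. Then $\Delta\tilde x\in\mathcal G_k$ for $\tilde\mu$-almost every $\tilde x=(x,\xi)$. Consider the continuous map
$$\tilde X^d\to X^d\times X^d,\qquad\bigl((x^{(i)},\xi^{(i)})\bigr)_{i\le d}\longmapsto\bigl((x^{(i)})_{i\le d},\ (\xi_i^{(i)})_{i\le d}\bigr).$$
It intertwines $\tilde T_1\times\dots\times\tilde T_d$ with the product of two copies of $T_1\times\dots\times T_d$. It sends $\Delta\tilde x$ to $(\Delta x,\xi)$. By Lemma 5.1, $(\Delta x,\xi)\in\mathcal G_k$ for $\tilde\mu$-almost every $(x,\xi)$.

Bounded convergence gives $\tilde\mu=\int\delta_x\otimes\nu_{\Delta x}\,d\mu(x)$. Hence $\Delta x\in\mathcal G_{k+1}$ for almost every $x$. ∎

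*Proof of Theorem A.* Suppose first that $f_1,f_2$ are bounded, say by $1$. Push $\mu$ forward to $(\mathbb D^2)^{\mathbb Z^2}$ by
$$x\longmapsto\bigl(f_1(T_1^mT_2^nx),\ f_2(T_1^mT_2^nx)\bigr)_{m,n\in\mathbb Z}.$$
This reduces us to a compact commuting system and continuous functions. By Theorem B, Proposition 7.1 applies to the class of all compact commuting systems with $d=2$. Now apply Proposition 6.2 with $\omega=\Delta x$ and $\phi=f_1\otimes f_2$.

For the general case we use a closure property:

$(*)$ *If each sequence $c^j$ is $k$-good and $\limsup_N\mathbb E_{n\le N}|c_n-c_n^j|\to0$ as $j\to\infty$, then $c$ is $k$-good.*

This holds for $k=0$ because nilsequences are bounded. It follows for all $k$ by induction, discarding countably many null sets at each step.

Let $f_i^j=f_i\mathbf 1_{|f_i|\le j}$, and let $c^j$ be the corresponding sequence. Let $\mathcal I_i$ be the invariant $\sigma$-algebra of $T_i$. By Hölder's inequality and Birkhoff's theorem, $\limsup_N\mathbb E_{n\le N}|c_n-c_n^j|$ is almost everywhere at most
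$$\sum_{i=1}^2\mathbb E\bigl(|f_i-f_i^j|^{r_i}\mid\mathcal I_i\bigr)^{1/r_i}\ \mathbb E\bigl(|f_{3-i}|^{r_{3-i}}\mid\mathcal I_{3-i}\bigr)^{1/r_{3-i}}.$$
Here a factor with infinite exponent is read as an $L^\infty$ norm. This expression tends to zero almost everywhere as $j\to\infty$, and $(*)$ completes the proof. ∎

*Proof of Corollary C.* On $X\times[0,1)^2$, define
$$\hat T_1(x,s_1,s_2)=\bigl(T_1^{\lfloor s_1+a_1\rfloor}x,\ \{s_1+a_1\},\ s_2\bigr),$$
and define $\hat T_2$ symmetrically. These maps are invertible, commute, and preserve the product of $\mu$ with Lebesgue measure. By Theorem A, for almost every $x$ and almost every $(s_1,s_2)$, the sequence
$$f_1(T_1^{\lfloor a_1n+s_1\rfloor}x)\,f_2(T_2^{\lfloor a_2n+s_2\rfloor}x)$$
is $k$-good for all $k$.

The set $\{n:\lfloor a_in+s_i\rfloor\ne\lfloor a_in\rfloor\}$ has density $s_i$ if $a_i$ is irrational. It is empty for small $s_i$ if $a_i$ is rational. Let $(s_1,s_2)\to(0,0)$ through the full-measure set of good parameters, and apply $(*)$. ∎

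**Remark.** Propositions 6.2 and 7.1 hold for every $d$. So a pointwise convergence theorem for $d$ commuting transformations would automatically give the corresponding multi-term return times theorem. They also apply to restricted classes. The systems $(X,\mu,T,T^2,\dots,T^d)$ with $T$ mixing form a class closed under Furstenberg self-joinings, because $\tilde\mu=\mu^{\otimes(d+1)}$ for them. Granting the preprint [O3], it follows that $\prod_{i=1}^df_i(T^{in}x)$ is almost surely $k$-good for all $k$ when $T$ is mixing and the $f_i$ are bounded. Nothing else in this paper depends on [O3].

## References

[A] I. Assani, *Multiple return times theorems for weakly mixing systems*, Ann. Inst. H. Poincaré Probab. Statist. 36 (2000).

[ADM] I. Assani, D. Duncan, R. Moore, *Pointwise characteristic factors for Wiener–Wintner double recurrence theorem*, Ergodic Theory Dynam. Systems 36 (2016).

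[Au] T. Austin, *On the norm convergence of non-conventional ergodic averages*, Ergodic Theory Dynam. Systems 30 (2010).

[B] J. Bourgain, *Double recurrence and almost sure convergence*, J. Reine Angew. Math. 404 (1990).

[BFKO] J. Bourgain, H. Furstenberg, Y. Katznelson, D. Ornstein, *Appendix on return-time sequences*, Publ. Math. IHÉS 69 (1989).

[CL] J.-P. Conze, E. Lesigne, *Théorèmes ergodiques pour des mesures diagonales*, Bull. Soc. Math. France 112 (1984).

[DKST] P. Durcik, V. Kovač, K. A. Škreb, C. Thiele, *Norm variation of ergodic averages with respect to two commuting transformations*, Ergodic Theory Dynam. Systems 39 (2019).

[DS] S. Donoso, W. Sun, *Pointwise convergence of some multiple ergodic averages*, Adv. Math. 330 (2018).

[FK] J. Fornal, B. Krause, *Double recurrence and almost sure convergence: primes and weighted theory*, arXiv:2603.22203.

[GT] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).

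[K] B. Krause, *A unified approach to two pointwise ergodic theorems: double recurrence and return times*, arXiv:2501.06877.

[KMPWW] D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, *The multilinear circle method and a question of Bergelson*, Ann. of Math., to appear.

[LMM] E. Lesigne, C. Mauduit, B. Mossé, *Le théorème ergodique le long d'une suite $q$-multiplicative*, Compositio Math. 93 (1994).

[O1] OpenAI, *The maximal triangular Hilbert transform at the symmetric point*, preprint, 24 September 2026, github.com/openai/math.

[O2] OpenAI, *Annular variation of the triangular Hilbert transform at the symmetric point*, preprint, 5 October 2026, github.com/openai/math.

[O3] OpenAI, *Pointwise multiple ergodic averages for mixing transformations*, preprint, 4 October 2026, github.com/openai/math.

[R] D. Rudolph, *Fully generic sequences and a multiple-term return-times theorem*, Invent. Math. 131 (1998).

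[Z1] P. Zorin-Kranich, *A double return times theorem*, arXiv:1506.05748.

[Z2] P. Zorin-Kranich, *Cube spaces and the multiple term return times theorem*, arXiv:1210.5202.

[Z3] P. Zorin-Kranich, *A uniform nilsequence Wiener–Wintner theorem for bilinear ergodic averages*, preprint, 2015.
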